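\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\text{-}\mathsf{LIN}}
\newcommand{\nae}{\mathsf{NAE}}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\E}{\mathbb E}

\title{Coloring 2-colorable hypergraphs with almost polynomially\\ many colors is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
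\maketitle

\begin{abstract}
We study approximate coloring of hypergraphs and the related \emph{covering number} of a constraint satisfaction problem (CSP), the least number of assignments that between them satisfy every constraint. For every $\eps>0$ and all $k\ge k_0=O(1/\eps)$ we prove the following.
\begin{enumerate}
\item It is NP-hard to color a 2-colorable $k$-uniform hypergraph on $N$ vertices with $2^{(\log N)^{1-\eps}}$ colors. The previous bound under $\mathrm P\ne\mathrm{NP}$ was polylogarithmic in $N$.
\item Under the exponential-time hypothesis, and in fact under a much weaker one, no polynomial-time algorithm colors such a hypergraph with $N^{1/(\log\log N)^{\eps}}$ colors.
\item For even $k$, it is NP-hard to tell whether a $k\lin$ instance has covering number at most $2$ or more than $(\log N)^{1-\eps}$. Under the same hypothesis the bound becomes $\log N/(\log\log N)^{\eps}$, whereas $O(\log N)$ assignments always suffice.
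\end{enumerate}
For linear equations of unbounded arity we obtain the optimal gap, $2$ versus $\Omega(\log N)$.
\end{abstract}

\section{Introduction}

How many colors does an efficient algorithm need for a hypergraph that is promised to be 2-colorable? Here a coloring must leave no edge monochromatic. For $k$-uniform hypergraphs on $N$ vertices, with $k\ge3$ fixed, all known polynomial-time algorithms use $N^{\Omega(1)}$ colors \cite{AKMR,CF,KNS}. The lower bounds are much smaller. Assuming $\mathrm P\neq\mathrm{NP}$, the best one we know of is $(\log N)^{\delta}$ for some $\delta>0$ \cite{Bha}. Assuming that NP has no quasi-polynomial-time algorithms, it is $2^{(\log N)^{c}}$ for a small constant $c>0$ (see Sec.~\ref{sec:recent}).

Guruswami, H{\aa}stad and Sudan \cite{GHS} and Dinur and Kol \cite{DK} proposed to study this question through \emph{covering}. The covering number $\nu(\Phi)$ of a CSP instance $\Phi$ is the least size of a set of assignments such that every constraint is satisfied by one of them. For the not-all-equal predicate $\nae$ it is the logarithm of the chromatic number, rounded up. For any fixed predicate, $O(\log N)$ random assignments satisfy every satisfiable constraint. So a polynomial lower bound for coloring would say that this trivial method of covering is optimal.

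Bhangale, Harsha and Varma \cite{BHV} showed, under a covering variant of the Unique Games Conjecture, that every non-odd predicate is hard to cover with a constant number of assignments. For $4\lin$, and for a class of predicates contained in $2k\lin$, they proved quasi-NP-hardness of the gap $2$ versus $\Omega(\log\log N)$. They asked whether $\log\log N$ can be raised to a power of $\log N$. We show that for large constant arity the gap is close to the full $\log N$.

\subsection{Our results}

An \emph{independent set} is a set of vertices that contains no edge. Color classes are independent, so an upper bound on independent sets is a lower bound on the number of colors.

\begin{theorem}[NP-hardness of coloring]\label{thm:np}
For every $\eps\in(0,1)$ there is $k_0=O(1/\eps)$ such that for all $k\ge k_0$ it is NP-hard to distinguish the following two kinds of $k$-uniform hypergraphs on $N$ vertices.
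\begin{itemize}
\item YES Case: The hypergraph is 2-colorable.
\item NO Case: Every independent set has fractional size less than $2^{-(\log N)^{1-\eps}}$.
\end{itemize}
\end{theorem}

A stronger assumption brings the gap much closer to a polynomial. The assumption below follows from the exponential-time hypothesis.

\begin{theorem}[Almost polynomial hardness]\label{thm:eth}
Assume that $\mathrm{3SAT}\notin\mathrm{DTIME}(2^{n^{\gamma}})$ for some $\gamma>0$. For every $\eps\in(0,1)$ there is $k_0=O(1/\eps)$ such that for all $k\ge k_0$, no polynomial-time algorithm distinguishes 2-colorable $k$-uniform hypergraphs from those in which every independent set has fractional size less than $N^{-1/(\log\log N)^{\eps}}$.
\end{theorem}

The same reduction applies to covering. The predicate $k\lin\subseteq\{0,1\}^k$ consists of the strings of odd parity. For even $k$ it is contained in $\nae$.

\begin{theorem}[Hardness of covering]\label{thm:cover}
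For every $\eps\in(0,1)$ there is $k_0=O(1/\eps)$ such that the following holds for every even $k\ge k_0$ and every predicate $k\lin\subseteq P\subseteq\nae$. Given a $P$-CSP instance $\Phi$ on $N$ variables, it is NP-hard to distinguish $\nu(\Phi)\le2$ from $\nu(\Phi)>(\log N)^{1-\eps}$. Under the assumption of Theorem~\ref{thm:eth}, no polynomial-time algorithm distinguishes $\nu(\Phi)\le2$ from $\nu(\Phi)>\log N/(\log\log N)^{\eps}$.
\end{theorem}

If the equations may have any number of variables, the remaining loss disappears.

\begin{theorem}[Optimal hardness for unbounded arity]\label{thm:unbounded}
There is $\delta>0$ such that, given a system $\Phi$ of linear equations over $\F_2$ of size $N$, it is NP-hard to distinguish $\nu(\Phi)\le2$ from $\nu(\Phi)\ge\delta\log N$.
\end{theorem}

Two things are left open. We do not reach $N^{\Omega(1)}$ colors for constant uniformity. Also, the arity grows with $1/\eps$, so we do not address the question of \cite{BHV} at arity~$4$.

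\subsection{Techniques}

The reductions of \cite{DK,BHV,GHHSV,KS17} encode the labels of a Label Cover instance by a long code or a low-degree long code. The gap is then limited by the length of that code and by the soundness of two-query PCPs. We use the Hadamard code instead, on top of a PCP with any constant number of queries. This takes three steps.

\paragraph{From linear tests to coloring (Section~\ref{sec:color}).}
Decoding a Hadamard code yields answers that respect linear constraints, but not others. So the outer PCP should have linear tests. A satisfiable linear system is easy to solve, and we therefore give the tests in \emph{pairs}: in the YES case one assignment passes at least one test from each pair. We show that any such system with $q$ queries and soundness $\sigma$ gives a 2-colorable $4q$-uniform hypergraph whose independent sets, in the NO case, have fractional size $O(q\sigma^{1/(2q+1)})$. Each vertex carries the name of an entire pair of tests. As a result no layering, smoothness or expansion is needed. Bounding independent sets instead of handling many assignments follows Holmerin \cite{Hol} and \cite{BHV}. The two covering assignments are in the spirit of the duplicate labels of \cite{DK}, and the Fourier calculation is of the kind introduced by H{\aa}stad \cite{Has}.

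\paragraph{Pairs of tests from matrix rank (Section~\ref{sec:paired}).}
If $A=aa^{T}$ with $a$ a Boolean vector and $a_0=1$, then for every Boolean vector $s$ one of $s^TA$ and $(s+e_0)^TA$ vanishes. If $A$ has rank $\rho$, either event has probability at most $2^{-\rho}$. This use of rank is due to Khot and Saket \cite{KS17}; see also Varma \cite{Var}, and Guruswami, Ren and Tang \cite{GRT} for the rank problem itself. Earlier reductions apply it to a separate matrix for each Label Cover vertex. We apply it once, to a single matrix for the whole instance. Label Cover soundness $1/\rho$ then suffices for error $2^{-\rho}$, which is why a polynomial-size Label Cover instance is enough.

\paragraph{Reading linear forms (Section~\ref{sec:reader}).}
It remains to read linear forms of this large matrix with few queries and small error, using only linear tests. We do so with the sum-check protocol \cite{LFKN} and $O(1/\eps)$ rounds of low-degree encoding. The recursion is that of Dinur, Fischer, Kindler, Raz and Safra \cite{DFKRS}, and the list-decoding notion of soundness comes from decodable PCPs \cite{MR,DH,DHK}. We need a version that is linear throughout and that allows errors far below the inverse of the input size, so we give a full proof. This step is the only obstacle to a polynomial gap. By Section~\ref{sec:color}, such a gap would follow from the analog of the sliding scale conjecture \cite{BGLR} for paired linear tests.

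\subsection{Recent work on approximate coloring}\label{sec:recent}

Superpolylogarithmic hardness for hypergraph coloring was first obtained by Guruswami, Harsha, H{\aa}stad, Srinivasan and Varma \cite{GHHSV}, building on Dinur and Guruswami \cite{DG}. Khot and Saket \cite{KS17} proved quasi-NP-hardness of coloring 2-colorable 12-uniform hypergraphs with $2^{(\log N)^{\Omega(1)}}$ colors. Varma \cite{Var} lowered the uniformity to $8$, and Huang \cite{Hua} obtained the exponent $1/10-o(1)$. The exponent $1-\eps$ was known for \emph{almost} 2-colorable 4-uniform hypergraphs, again under a quasi-polynomial reduction \cite{KS14}.

For the smallest uniformities the known gaps are lower, and our results do not improve them. Bhangale, Krishna Priya KM and Rubin-Toles \cite{BKR} recently proved quasi-NP-hardness of coloring 2-colorable 3-uniform hypergraphs with $O((\log N)^{1/8})$ colors. Recent preprints \cite{FMW,OAI} establish NP-hardness of coloring 3-colorable graphs with any constant number of colors. We use none of these results.

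\subsection*{Organization}

Section~\ref{sec:prelim} collects definitions and states the theorem on reading linear forms. Theorems~\ref{thm:np}, \ref{thm:eth} and \ref{thm:cover} are proved in Sections~\ref{sec:color} and \ref{sec:paired}, and Theorem~\ref{thm:unbounded} in Section~\ref{sec:unbounded}. The theorem on reading linear forms is proved in Section~\ref{sec:reader}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. Constants in $O(\cdot)$ may depend on $\eps$, except in the expression $O(1/\eps)$.

\subsection{Covering CSPs}

For $P\subseteq\{0,1\}^k$, a $P$-CSP instance consists of a set of variables and a set of $k$-tuples of variables, called constraints. A variable may repeat within a tuple. We do not need negations. An assignment satisfies a constraint if its values on the tuple lie in $P$. The \emph{constraint hypergraph} has one edge for each constraint, namely its set of variables.

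\begin{fact}\label{fact:cover}
If $P\subseteq\nae$ and every independent set of the constraint hypergraph of $\Phi$ has fractional size at most $2^{-t}$, then $\nu(\Phi)\ge t$.
\end{fact}

Indeed, the values of $s$ covering assignments split the variables into $2^s$ independent sets.

\subsection{Label Cover}

A Label Cover instance $G$ consists of a bipartite graph $(U,V,E)$, alphabets $\Sigma_U$ and $\Sigma_V$, and a possibly partial map $\pi_e:\Sigma_V\to\Sigma_U$ for each edge. A labeling satisfies $e=(u,v)$ if $\pi_e$ sends the label of $v$ to the label of $u$. The largest fraction of edges satisfied by a labeling is $\val(G)$. We say that $G$ has \emph{size} $M$ if $|U|+|V|+|E|+|\Sigma_U|+|\Sigma_V|\le M$.

\begin{theorem}[Hardness of Label Cover]\label{thm:lc}
There are the following reductions from 3SAT formulas of size $n$ to Label Cover instances $G$ of size $M\ge n$. In both, satisfiable formulas give $\val(G)=1$.
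\begin{enumerate}
\item \emph{(Dinur and Steurer \cite{DS})} A polynomial-time reduction in which unsatisfiable formulas give $\val(G)\le1/\log M$.
\item \emph{(\cite{AS,ALMSS,Raz})} For every $r$, a reduction with time and size $n^{O(r)}$ in which unsatisfiable formulas give $\val(G)\le2^{-\Omega(r)}$.
\end{enumerate}
\end{theorem}

\subsection{Fourier analysis and small-bias sets}

For $X\subseteq\F_2^L$ of density $\beta$, let $\mu_X(\xi)=\big(\E_a 1_X(a)(-1)^{\ip{a,\xi}}\big)^2$. Then $\mu_X(0)=\beta^2$, $\sum_\xi\mu_X(\xi)=\beta\le1$, and
\begin{equation}\label{eq:auto}
\Pr_a[a\in X,\ a+g\in X]=\sum_\xi\mu_X(\xi)(-1)^{\ip{g,\xi}}.
\end{equation}

A multiset $\cS\subseteq\F_2^n$ is \emph{$\eta$-biased} if $|\E_{s\in\cS}(-1)^{\ip{s,y}}|\le\eta$ for all $y\ne0$. One can be constructed in time $\poly(n/\eta)$ \cite{NN,AGHP}. Expanding the indicator of a point in characters gives the following.

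\begin{fact}\label{fact:bias}
If $\cS$ is $\eta$-biased and $T$ is an $\F_2$-linear map of rank $\rho$, then $\Pr_{s\in\cS}[Ts=y]\le2^{-\rho}+\eta$ for every $y$.
\end{fact}

\subsection{Readers for linear forms}

Let $\cZ$ be a finite-dimensional vector space over a field $\F$ with $Q$ elements. A \emph{cell} is a name $c$ together with a linear map $E_c:\cZ\to\F^{\ell_c}$. An assignment $\Pi$ gives each cell a value $\Pi(c)\in\F^{\ell_c}$. A tuple of cells is \emph{consistent} under $\Pi$ if there is one $z\in\cZ$ with $\Pi(c)=E_c(z)$ for all cells $c$ of the tuple.

\begin{definition}[Reader]
A $(q,\ell,R,\Lambda,\delta)$-reader for $\cZ$ has a set of \emph{main cells}, and for each linear form $\varphi:\cZ\to\F$ a separate set of \emph{$\varphi$-cells}. One of the $\varphi$-cells is the \emph{value cell} $v_\varphi$, whose map is $\varphi$. All cells have $\ell_c\le\ell$. The reader also has a set $\Omega$ of at most $Q^R$ \emph{seeds}. Each form $\varphi$ and seed $\omega$ determine a \emph{query}: a tuple of $q$ distinct main cells and $\varphi$-cells that includes $v_\varphi$.

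The following must hold. For every assignment to the main cells there is a list $\cL\subseteq\cZ$ with $|\cL|\le\Lambda$ such that, for every $\varphi$ and every assignment to the $\varphi$-cells with $\Pi(v_\varphi)\notin\varphi(\cL)$,
\[
\Pr_{\omega\in\Omega}[\text{the query of $(\varphi,\omega)$ is consistent}]\le\delta .
\]
\end{definition}

\begin{theorem}[Readers with constantly many queries]\label{thm:reader}
For every $\eps\in(0,1)$ there are integers $q=O(1/\eps)$ and $C\ge8$ such that the following holds for all large $M$ and all integers $t\ge2\log\log M$. Let $\theta=\log M$ and $Q=2^{Ct}$. Every $\F_Q$-space of dimension at most $M^4$ has a $(q,\ell,R,\Lambda,\delta)$-reader with
\[
\ell=\lfloor\theta^{\eps}\rfloor,\qquad R=C(\theta/t+\theta^{\eps}),\qquad\Lambda=\sqrt Q,\qquad\delta=2^{-t-1}.
\]
The cells of a query and their maps can be computed in time $\poly(M,Q^R)$.
\end{theorem}

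\section{Hardness of Covering and Coloring}\label{sec:color}

Our first three theorems are different settings of the parameter $t$ in one reduction.

\begin{theorem}\label{thm:red}
For every $\eps\in(0,1)$ there are an even $k_0=O(1/\eps)$ and a constant $C$ such that the following holds for all large $M$ and all integers $t\ge2\log\log M$. From a Label Cover instance $G$ of size $M$ one can construct, in time $M^C2^{Ct(\log M)^{\eps}}$, a $k_0\lin$ instance $\Phi$ on $N$ variables, where $2^{2t}\le N\le M^C2^{Ct(\log M)^\eps}$, such that:
\begin{itemize}
\item YES Case: If $\val(G)=1$, then $\nu(\Phi)\le2$ and the constraint hypergraph is 2-colorable.
\item NO Case: If $\val(G)<1/(Ct)$, then every independent set has fractional size at most $2^{-t}$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:np}, \ref{thm:eth} and \ref{thm:cover}]
We first adjust the arity. To get a $k$-uniform hypergraph for $k\ge k_0$, replace each edge by all $k$-sets containing it. Proper colorings stay proper. An independent set of the new hypergraph with at least $k$ vertices is independent in the old one. Since $2^{-t}N\ge2^t\ge k$ for large $M$, the NO case is preserved. To get a $k\lin$ instance for even $k\ge k_0$, append to each constraint $k-k_0$ copies of its first variable. This changes neither the equations nor the constraint hypergraph. Viewed as a $P$-CSP with $k\lin\subseteq P\subseteq\nae$, the instance has $\nu\le2$ in the YES case and $\nu\ge t$ in the NO case, by Fact~\ref{fact:cover}. It remains to choose $t$.

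For NP-hardness, use part 1 of Theorem~\ref{thm:lc}. Apply Theorem~\ref{thm:red} with $\eps/2$ in place of $\eps$ and $t=\lceil(\log M)^{1-\eps/2}\rceil$. For large $M$ we have $1/\log M<1/(Ct)$. The time and the size are at most $M^{3C}$, so $(\log N)^{1-\eps}<t$. This gives Theorem~\ref{thm:np} and the first part of Theorem~\ref{thm:cover}.

For the other statements we may assume $\gamma<1$. Apply Theorem~\ref{thm:red} with $\eps/3$ in place of $\eps$ and $t=\lceil n^{\gamma/2}\rceil$. Use part 2 of Theorem~\ref{thm:lc} with $r=O(\log n)$ large enough to make the soundness less than $1/(Ct)$. Then $\log M=O(\log^2n)$, so $\log N\le T$ for some $T=\Theta\big(t(\log n)^{2\eps/3}\big)$. The function $x/(\log x)^\eps$ is increasing for large $x$, and $\log T\ge(\gamma/2)\log n$. Hence for large $n$,
\[
\frac{\log N}{(\log\log N)^\eps}\le\frac{T}{(\log T)^\eps}=O\big(t(\log n)^{-\eps/3}\big)<t .
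\]
A polynomial-time distinguisher would therefore decide 3SAT in time $2^{O(T)}\le2^{n^\gamma}$.
\end{proof}

The proof of Theorem~\ref{thm:red} passes through the following problem.

\begin{definition}[Paired linear system]
A \emph{paired $(q,L)$-system} has a set of cells, each taking a value in $\F_2^L$, and a multiset of ordered pairs of tests. A test $T$ consists of $q\ge2$ distinct cells and a possibly empty affine subspace $\Acc_T\subseteq(\F_2^L)^q$ with $0\notin\Acc_T$. An assignment \emph{passes} $T$ if its values on these cells form an element of $\Acc_T$. The system is \emph{pair-satisfiable} if some assignment passes at least one test of every pair. Its \emph{value} is the largest fraction of all tests passed by one assignment.
\end{definition}

\begin{theorem}\label{thm:paired}
For every $\eps\in(0,1)$ there are $q=O(1/\eps)$ and a constant $C$ such that the following holds for all large $M$ and all integers $t\ge2\log\log M$. From a Label Cover instance $G$ of size $M$ one can construct, in time $M^C2^{Ct(\log M)^\eps}$, a paired $(q,L)$-system with $t\le L\le Ct(\log M)^\eps$, such that:
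\begin{itemize}
\item YES Case: If $\val(G)=1$, the system is pair-satisfiable.
\item NO Case: If $\val(G)<1/(Ct)$, the system has value at most $2^{-t}$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:paired} is proved in Section~\ref{sec:paired}. We now turn an arbitrary paired $(q,L)$-system into a $4q\lin$ instance $\Phi$.

For a pair $\kappa=(T_0,T_1)$, let $c_1(\kappa),\dots,c_q(\kappa)$ be the cells of $T_0$ and $c_{q+1}(\kappa),\dots,c_{2q}(\kappa)$ those of $T_1$. The variables of $\Phi$ are all $(\kappa,x)$, where $\kappa$ is a pair of the multiset and $x=(x_1,\dots,x_{2q})\in(\F_2^L)^{2q}$. A \emph{check} for a test $T$ is a vector $g\in(\F_2^L)^q$ with $\ip{g,a}=1$ for all $a\in\Acc_T$. Checks exist because $0\notin\Acc_T$. There is one constraint for every possible run of the following test on an assignment $f$.

\paragraph{Hadamard Code Test $\mathcal T_1$}
\begin{enumerate}
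\item Choose a pair $\kappa=(T_0,T_1)$, a check $(g_1,\dots,g_q)$ for $T_0$, and a check $(g_{q+1},\dots,g_{2q})$ for $T_1$.
\item For each $i\le2q$, choose any variable $(\kappa_i,x^i)$ with $c_i(\kappa_i)=c_i(\kappa)$. Let $y^i$ be $x^i$ with $g_i$ added to its $i$-th block.
\item Accept iff $\sum_{i=1}^{2q}\big(f(\kappa_i,x^i)+f(\kappa_i,y^i)\big)=1\pmod2$.
\end{enumerate}

\begin{lemma}[Completeness]\label{lem:c1}
If the system is pair-satisfiable, then $\nu(\Phi)\le2$ and the constraint hypergraph is 2-colorable.
\end{lemma}

\begin{proof}
Let $\Pi$ pass a test of every pair. For $\beta\in\{0,1\}$ let $J_\beta=\{\beta q+1,\dots,\beta q+q\}$ and
\[
f_\beta(\kappa,x)=\sum_{i\in J_\beta}\ip{x_i,\Pi(c_i(\kappa))}.
\]
Fix a run of $\mathcal T_1$ and put $b_i=\ip{g_i,\Pi(c_i(\kappa))}$. Since $c_i(\kappa_i)=c_i(\kappa)$, the sum $f_\beta(\kappa_i,x^i)+f_\beta(\kappa_i,y^i)$ equals $b_i$ if $i\in J_\beta$, and $0$ otherwise. Choose $\beta$ such that $\Pi$ passes $T_\beta$. Then $\sum_{i\in J_\beta}b_i=1$, so $f_\beta$ satisfies the constraint. Moreover some $b_i$ equals $1$, and for this $i$ the coloring $f_0+f_1$ gives different colors to $(\kappa_i,x^i)$ and $(\kappa_i,y^i)$.
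\end{proof}

\begin{lemma}[Soundness]\label{lem:s1}
If the system has value at most $\sigma$, then every independent set has fractional size at most $4q\,\sigma^{1/(2q+1)}$.
\end{lemma}

\begin{proof}
Let $I$ be an independent set of fractional size $\alpha>0$. Call a pair $\kappa$ \emph{good} if $I$ contains at least an $\alpha/2$ fraction of the variables $(\kappa,x)$. At least an $\alpha/2$ fraction of the pairs are good.

Consider a position $i$ and a cell $c$ such that $c=c_i(\kappa')$ for some good pair $\kappa'$, and fix one such $\kappa'$. By averaging, we can fix all blocks of $x$ except the $i$-th so that the set
\[
X_{i,c}=\{x_i:(\kappa',x)\in I\}\subseteq\F_2^L
\]
has density at least $\alpha/2$. Write $\mu_{i,c}=\mu_{X_{i,c}}$, and let $F_{i,c}(g)$ be the quantity \eqref{eq:auto} for this set. If $F_{i,c}(g)>0$, then Step 2 of $\mathcal T_1$, run at position $i$ with cell $c$ and $g_i=g$, can choose both of its variables inside $I$.

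Now let $\kappa$ be a good pair, with cells $c_i=c_i(\kappa)$. If both of its tests had a check for which all the corresponding values $F_{i,c_i}(g_i)$ were positive, then $I$ would contain an edge. So one of the tests, say $T$, has no such check. Let $J$ be its set of positions. Averaging over a uniformly random check $g$ for $T$ gives
\begin{equation}\label{eq:zero}
0=\E_g\prod_{i\in J}F_{i,c_i}(g_i)=\sum_{\xi}\Big(\prod_{i\in J}\mu_{i,c_i}(\xi_i)\Big)\E_g(-1)^{\ip{g,\xi}}.
\end{equation}
If $\Acc_T$ were empty, $g$ would be uniform and the right side would equal the positive term with $\xi=0$. So $\Acc_T=a+W$ for a subspace $W$ and some $a\notin W$. The checks are the $g\in W^\perp$ with $\ip{g,a}=1$. Hence $\E_g(-1)^{\ip{g,\xi}}$ equals $1$ on $W$, $-1$ on $\Acc_T$, and $0$ elsewhere. By \eqref{eq:zero},
\begin{equation}\label{eq:mass}
\sum_{\xi\in\Acc_T}\prod_{i\in J}\mu_{i,c_i}(\xi_i)=\sum_{\xi\in W}\prod_{i\in J}\mu_{i,c_i}(\xi_i)\ge\prod_{i\in J}\mu_{i,c_i}(0)\ge(\alpha/2)^{2q}.
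\end{equation}

Define a random assignment as follows. Each cell $c$ independently picks a uniform position $i\le2q$. If $X_{i,c}$ is defined, the cell takes the value $\xi$ with probability $\mu_{i,c}(\xi)$. With all remaining probability it takes the value $0$. The cells of a test are distinct, so by \eqref{eq:mass} every good pair has a test that is passed with probability at least $(2q)^{-q}(\alpha/2)^{2q}$. These tests form at least an $\alpha/4$ fraction of all tests. Therefore $\sigma\ge\frac12(2q)^{-q}(\alpha/2)^{2q+1}$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Apply Theorem~\ref{thm:paired} with $t'=(2q+1)(t+\lceil\log4q\rceil)=O(t)$ in place of $t$, and construct $\Phi$ as above, with $k_0=4q$. The number of variables $N$ is $2^{2qL}$ times the number of pairs, and the constraints can be listed in time $\poly(N)$. Lemmas~\ref{lem:c1} and \ref{lem:s1} give the two cases, since $4q\cdot2^{-t'/(2q+1)}\le2^{-t}$.
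\end{proof}

\section{Hardness of Paired Linear Systems}\label{sec:paired}

In this section we prove Theorem~\ref{thm:paired}. We first encode a Label Cover instance $G$ of size $M$ as a space of matrices over a field $\F$ of characteristic $2$. The index set $\cI$ consists of the symbol $0$ and all pairs $(w,i)$, where $w$ is a vertex and $i$ is a label in its alphabet. Thus $|\cI|\le M^2$. For $A\in\F^{\cI\times\cI}$, abbreviate the diagonal entry $A_{(w,i),(w,i)}$ to $A[w,i]$. Let $\cZ$ be the linear space of all $A$ such that
\begin{enumerate}
\item[(i)] $A_{(w,i),(w,j)}=0$ for every vertex $w$ and all labels $i\ne j$;
\item[(ii)] $\sum_iA[w,i]=A_{00}$ for every vertex $w$;
\item[(iii)] $A[u,i]=\sum_{j:\,\pi_e(j)=i}A[v,j]$ for every edge $e=(u,v)$ and every $i\in\Sigma_U$.
\end{enumerate}

\begin{claim}\label{claim:rank}
If $\val(G)=1$, then $aa^T\in\cZ$ for some $a\in\{0,1\}^\cI$ with $a_0=1$. If $\val(G)<1/\rho$, then every $A\in\cZ$ with $A_{00}\ne0$ has rank greater than $\rho$.
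\end{claim}

\begin{proof}
For the first part, take a satisfying labeling and let $a_{(w,i)}=1$ exactly when $w$ has label $i$.

For the second, suppose that $A_{00}\ne0$ and $A$ has rank at most $\rho$. Let $Y_w=\{i:A[w,i]\ne0\}$. By (ii), $Y_w$ is nonempty. By (i), the block of $A$ indexed by $w$ is diagonal, so $|Y_w|\le\rho$. By (iii), $Y_u\subseteq\pi_e(Y_v)$ for each edge $e=(u,v)$. Giving each $w$ an independent uniform label from $Y_w$ therefore satisfies each edge with probability at least $1/\rho$.
\end{proof}

Take $q$, $C$, $\F=\F_Q$ and the reader for $\cZ$ from Theorem~\ref{thm:reader}. Write $Q=2^b$, where $b=Ct$. We identify $\F$ with $\F_2^b$ and pad the values of all cells with zeros to $L=b\ell$ bits. Let $\cS\subseteq\F_2^\cI$ and $\cS'\subseteq\F^\cI$ be $(1/Q)$-biased multisets, the second viewed as a subset of $\F_2^{b|\cI|}$. Let $e_0$ be the unit vector with index $0$. There is one pair of tests for each outcome of Step 1 below.

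\paragraph{Rank Test $\mathcal T_2$}
\begin{enumerate}
\item Choose $s\in\cS$, $s'\in\cS'$, $r\in\F\setminus\{0\}$ and a seed $\omega$.
\item For $\beta\in\{0,1\}$, define the linear form
\[
\varphi_\beta(A)=(s+\beta e_0)^TA\,s'+rA_{00}.
\]
\item The test $T_\beta$ reads the query of $(\varphi_\beta,\omega)$. It accepts iff this query is consistent and the value cell $v_{\varphi_\beta}$ contains $r$.
\end{enumerate}

The accepted answers are the image of $\{A\in\cZ:\varphi_\beta(A)=r\}$ under a linear map. So they form an affine subspace, possibly empty. It does not contain $0$, because $r\neq0$. Thus we have a paired $(q,L)$-system. It has at most $\poly(M,Q)\,Q^R\le M^{O(1)}2^{O(t(\log M)^\eps)}$ pairs, and it can be written down in time of the same form.

\begin{lemma}[Completeness]\label{lem:c2}
If $\val(G)=1$, the system is pair-satisfiable.
\end{lemma}

\begin{proof}
Let $A=aa^T$ be as in Claim~\ref{claim:rank}, and assign $E_c(A)$ to every cell $c$. Every query is consistent. For $\beta=\ip{s,a}\in\F_2$ we have $(s+\beta e_0)^Ta=0$. Hence $\varphi_\beta(A)=r$, and $T_\beta$ is passed.
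\end{proof}

\begin{lemma}[Soundness]\label{lem:s2}
If $\val(G)<1/b$, the system has value at most $2^{-t}$.
\end{lemma}

\begin{proof}
We first show that for each fixed $A\in\cZ$ and each $\beta$,
\begin{equation}\label{eq:fixed}
\Pr_{s,s',r}[\varphi_\beta(A)=r]\le4/Q .
\end{equation}
Put $y=(s+\beta e_0)^TA$. The event is $y\,s'=r(1+A_{00})$. If $A_{00}\ne1$, it holds for at most one $r$, so its probability is at most $1/(Q-1)$.

If $A_{00}=1$, then $A$ has rank greater than $b$ by Claim~\ref{claim:rank}. Rows that are independent over $\F$ are independent over $\F_2$, so the $\F_2$-linear map $s\mapsto s^TA$ has rank greater than $b$. By Fact~\ref{fact:bias}, $\Pr[y=0]\le2/Q$. For $y\ne0$, the map $s'\mapsto y\,s'$ is onto $\F$, so $\Pr[y\,s'=0]\le2/Q$ by the same fact. This proves \eqref{eq:fixed}.

Now fix an assignment, and let $\cL$ be the list that the reader associates with its main cells. By \eqref{eq:fixed}, $r\in\varphi_\beta(\cL)$ with probability at most $4\Lambda/Q$. When $r\notin\varphi_\beta(\cL)$, either the value cell does not contain $r$ and the test fails, or the query is consistent for at most a $\delta$ fraction of the seeds. So the fraction of tests passed is at most $4Q^{-1/2}+2^{-t-1}\le2^{-t}$.
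\end{proof}

Lemmas~\ref{lem:c2} and \ref{lem:s2} prove Theorem~\ref{thm:paired}.

\section{Optimal Hardness for Unbounded Arity}\label{sec:unbounded}

Without a bound on the arity, linear forms can be read directly and no reader is needed.

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
Take $G$ from part 1 of Theorem~\ref{thm:lc}, and let $\rho=\lfloor\log M\rfloor-1$. Let $\cZ$ be the space of Section~\ref{sec:paired} over $\F_2$, and let $\cS\subseteq\F_2^\cI$ be $2^{-\rho}$-biased. The variables are the coordinates of $(A,A')\in\cZ\times\cZ$ in some basis. For all $s,u,u'\in\cS$ include the equation $\lambda(A,A')=1$, where
\[
\lambda(A,A')=s^TAu+A_{00}+(s+e_0)^TA'u'+A'_{00}.
\]
The system has size $\poly(M)$. In the YES case, $(aa^T,0)$ satisfies the equations with $\ip{s,a}=0$, and $(0,aa^T)$ satisfies the others.

In the NO case we claim that $\E_\lambda(-1)^{\lambda(A,A')}\ge-3\cdot2^{-\rho}$ for all $(A,A')$. Fix $s$. Unless both $s^TA$ and $(s+e_0)^TA'$ vanish, the average over $u,u'$ has absolute value at most $2^{-\rho}$. If both vanish, the average is $(-1)^{A_{00}+A'_{00}}$. When this sign is negative, one of the two matrices has rank greater than $\rho$ by Claim~\ref{claim:rank}. By Fact~\ref{fact:bias}, both vectors then vanish for at most a $2\cdot2^{-\rho}$ fraction of the $s$. The claim follows.

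Let $W$ be the span of any $\rho-2$ assignments. Then
\[
\Pr_\lambda[\lambda\text{ vanishes on }W]=\frac1{|W|}\sum_{w\in W}\E_\lambda(-1)^{\lambda(w)}\ge\frac1{|W|}-3\cdot2^{-\rho}>0 .
\]
So some equation is violated by all of these assignments, and $\nu>\rho-2=\Omega(\log N)$.
\end{proof}

\section{Readers with Constantly Many Queries}\label{sec:reader}

In this section we prove Theorem~\ref{thm:reader}. Degrees are total degrees, and $Q=|\F|$. We use the line-point test, first analyzed for small agreement by Arora and Sudan \cite{AS03}. The next statement is the multivariate low-degree test of \cite{HKSS}, with the agreement lost there set to $\eta/2$.

\begin{theorem}[Harsha, Kumar, Saptharishi and Sudan \cite{HKSS}]\label{thm:ldt}
There is an absolute constant $c\ge8$ such that the following holds whenever $n\ge2$, $d\ge1$, $0<\eta\le1/2$ and $Q\ge(d/\eta)^c$. Let $f:\F^n\to\F$, and let a polynomial $B_{\mathfrak l}$ of degree at most $d$ be given on each line $\mathfrak l$. If $\Pr_{\mathfrak l,\,p\in\mathfrak l}[B_{\mathfrak l}(p)=f(p)]\ge\eta$, then some polynomial of degree at most $d$ agrees with $f$ on at least an $\eta/2$ fraction of $\F^n$.
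\end{theorem}

We need its standard list-decoding form. For a set $\cP$ of polynomials, write $\cP(p)=\{P(p):P\in\cP\}$.

\begin{lemma}\label{lem:list}
With $n,d,\eta,Q$ as in Theorem~\ref{thm:ldt}, every $f:\F^n\to\F$ has a set $\cP$ of at most $8/\eta$ polynomials of degree at most $d$ such that
\[
\E_{\mathfrak l}\ \max_{\deg B\le d}\ \Pr_{p\in\mathfrak l}\big[B(p)=f(p)\notin\cP(p)\big]\le\eta .
\]
\end{lemma}

\begin{proof}
Let $\cP$ consist of the polynomials of degree at most $d$ that agree with $f$ on at least an $\eta/4$ fraction of the points. Two of them agree on at most a $d/Q$ fraction. If there were $s=\lfloor8/\eta\rfloor+1$ of them, inclusion--exclusion would give $1\ge s\eta/4-s^2d/(2Q)>1$, since $s\le9/\eta$ and $Q\ge64d/\eta^2$.

Suppose the inequality fails. Define $\tilde f(p)=f(p)$ if $f(p)\notin\cP(p)$, and $\tilde f(p)=p_1^{d+1}$ otherwise. By Theorem~\ref{thm:ldt}, some $P$ of degree at most $d$ agrees with $\tilde f$ on an $\eta/2$ fraction of the points. It agrees with $p_1^{d+1}$ on at most a $(d+1)/Q\le\eta/4$ fraction. So $P(p)=f(p)\notin\cP(p)$ on at least an $\eta/4$ fraction of the points. But then $P\in\cP$, a contradiction.
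\end{proof}

\subsection{One step of composition}

\begin{lemma}\label{lem:compose}
There is an absolute constant $C_1$ such that the following holds. Let $m\ge1$, $h\ge2$, $d=3mh$, $\Lambda\ge1$, $0<\delta\le1/2$ and $Q\ge(d\Lambda/\delta)^{C_1}$. Suppose that all spaces of dimension at most $d^5$ have $(q,\ell,R,\Lambda,\delta)$-readers with a common seed set. Then all spaces of dimension at most $h^m$ have $(q+3,\ \ell,\ R+3m+6,\ 32\Lambda/\delta,\ 2\delta)$-readers with a common seed set.
\end{lemma}

\begin{proof}
Fix $H\subseteq\F$ of size $h$ and distinct $\lambda_0,\dots,\lambda_m\in\F$. Index a basis of the given space $\cZ$ by a subset of $H^m$. Write $z_e$ for the coordinates of $z\in\cZ$ and $\varphi_e$ for the coefficients of a form $\varphi$, with zeros at unused indices. Let $\hat z$ and $\hat\varphi$ be the polynomials on $\F^m$ of individual degrees less than $h$ that take these values on $H^m$.

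\paragraph{The polynomials.}
Fix $\varphi$. On $\F^{m+1}$, let $P_z(\lambda,x)=\hat z(x)$. Let $S_z(\lambda,x)$ be the polynomial of degree at most $m$ in $\lambda$ with
\[
S_z(\lambda_i,x)=\sum_{e\in H^{m-i}}\hat\varphi(x_1,\dots,x_i,e)\,\hat z(x_1,\dots,x_i,e)\qquad(0\le i\le m).
\]
Both have degree at most $d$ and depend linearly on $z$. Only $S_z$ depends on $\varphi$. Write $x^{i\to a}$ for $x$ with its $i$-th coordinate replaced by $a$. For every $x\in\F^m$, the triple $(y,P,S)=(\varphi(z),P_z,S_z)$ satisfies
\begin{equation}\label{eq:sum}
\begin{aligned}
y&=S(\lambda_0,x),\\
S(\lambda_{i-1},x)&=\textstyle\sum_{a\in H}S(\lambda_i,x^{i\to a})\qquad(1\le i\le m),\\
S(\lambda_m,x)&=\hat\varphi(x)P(\lambda_m,x).
\end{aligned}
\end{equation}

Conversely, let $P,S$ be any polynomials of degree at most $d$. Let $z^P\in\cZ$ have coordinates $P(\lambda_m,e)$. If \eqref{eq:sum} holds for all $x$, then substituting each equation into the preceding one gives $y=\sum_{e\in H^m}\hat\varphi(e)P(\lambda_m,e)=\varphi(z^P)$. Each equation has degree at most $2d$ in $x$. By the Schwartz--Zippel lemma,
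\begin{equation}\label{eq:sz}
y\ne\varphi(z^P)\quad\Longrightarrow\quad\Pr_x[(y,P,S)\text{ satisfies \eqref{eq:sum} at }x]\le2d/Q .
\end{equation}

\paragraph{The surfaces.}
For a given $x$, the equations \eqref{eq:sum} involve $K=m+1+mh\le d$ points $p_1,\dots,p_K\in\F^{m+1}$, counted with repetition. Fix distinct $\alpha_1,\dots,\alpha_K\in\F$. Let $\Gamma_x$ be the curve of degree less than $K$ with $\Gamma_x(\alpha_j)=p_j$. For $u,w\in\F^{m+1}$ with $w\neq0$, define
\[
\Gamma(\tau,\sigma)=\Gamma_x(\tau)+\prod_{j=1}^K(\tau-\alpha_j)\cdot u+\sigma w .
\]
We regard the triple $(x,u,w)$ as the name of the surface $\Gamma$. Let $\cZ_\Gamma$ be the image of the linear map
\[
\Psi_\Gamma(z)=\big(\varphi(z),\ P_z\circ\Gamma,\ S_z\circ\Gamma\big).
\]
The last two entries are bivariate polynomials of degree at most $d^2$. So $\dim\cZ_\Gamma\le1+2(d^2+1)^2\le d^5$, and $\cZ_\Gamma$ has a reader. We call it the \emph{inner} reader.

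\paragraph{The new reader.}
There is one main cell for each $p\in\F^{m+1}$, with map $z\mapsto P_z(p)$. The $\varphi$-cells are the value cell $v_\varphi$, one cell for each $p$ with map $z\mapsto S_z(p)$, and, for each $\Gamma$, a separate copy of all cells of the inner reader, with their maps composed with $\Psi_\Gamma$. A query is generated as follows.
\begin{enumerate}
\item Choose $x$, $u$ and $w\ne0$ uniformly. They determine $\Gamma$.
\item Choose $\tau\in\F\setminus\{\alpha_1,\dots,\alpha_K\}$ and $\sigma\in\F$ uniformly, and let $p=\Gamma(\tau,\sigma)$.
\item Choose $r_1,r_2\in\F$ uniformly. Define a form on $\cZ_\Gamma$ by
\[
\psi(y',B,B')=y'+r_1B(\tau,\sigma)+r_2B'(\tau,\sigma).
\]
\item Choose an inner seed $\omega$. Query $v_\varphi$, the two cells of $p$, and the inner query of $(\psi,\omega)$.
\end{enumerate}
This reads $q+3$ distinct cells and uses $3m+6$ field elements besides $\omega$. The seed set does not depend on $\cZ$ or $\varphi$.

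\paragraph{Soundness.}
Put $\eta=\delta/(4\Lambda)$ and $\Lambda'=8/\eta=32\Lambda/\delta$. Choose $C_1$ so large that $Q\ge(d/\eta)^c$ and $Q\ge14\Lambda\Lambda'^2d^2/\delta$. Let $f:\F^{m+1}\to\F$ be the assignment to the main cells, and let $\cP$ be its list from Lemma~\ref{lem:list}. Define $\cL=\{z^P:P\in\cP\}$, so that $|\cL|\le\Lambda'$.

Fix $\varphi$ and an assignment to the $\varphi$-cells whose value cell contains some $y\notin\varphi(\cL)$. Let $f'$ be the assignment to the cells $z\mapsto S_z(p)$, and let $\cP'$ be its list from Lemma~\ref{lem:list}. For each $\Gamma$, let $\cL_\Gamma\subseteq\cZ_\Gamma$ be the list of the inner reader. It depends on $(x,u,w)$, but not on $\tau,\sigma,r_1,r_2$ or $\omega$.

If the query is consistent, then the inner query is consistent, and the inner value cell contains $y+r_1f(p)+r_2f'(p)$. By the soundness of the inner reader, the probability that the query is consistent while this value lies outside $\psi(\cL_\Gamma)$ is at most $\delta$. If the value lies in $\psi(\cL_\Gamma)$, then some $(y',B,B')\in\cL_\Gamma$ satisfies
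\[
(y-y')+r_1\big(f(p)-B(\tau,\sigma)\big)+r_2\big(f'(p)-B'(\tau,\sigma)\big)=0 .
\]
Over the choice of $r_1,r_2$, the probability that this holds for a list element whose three differences are not all zero is at most $\Lambda/Q$.

It remains to bound, for each $j\le\Lambda$, the probability that $\cL_\Gamma$ has a $j$-th element $(y',B,B')$ and that
\[
y'=y,\qquad B(\tau,\sigma)=f(p),\qquad B'(\tau,\sigma)=f'(p).
\]
If this happens, then one of the following three events occurs.

\begin{enumerate}
\item[(a)] \emph{$B(\tau,\sigma)=f(p)\notin\cP(p)$, or the same for $B',f',\cP'$.}
Since $\tau$ avoids the $\alpha_j$, the point $\Gamma(\tau,0)$ is uniform and independent of $w$. So $\sigma\mapsto\Gamma(\tau,\sigma)$ is a uniformly random line, and given $(x,u,w,\tau)$ the point $p$ is uniform on it. By the definition of $\cZ_\Gamma$, the polynomials $B(\tau,\cdot)$ and $B'(\tau,\cdot)$ have degree at most $d$. By Lemma~\ref{lem:list}, this event has probability at most $2\eta$.

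\item[(b)] \emph{$B(\tau,\sigma)=P(p)$ for some $P\in\cP$ with $B\ne P\circ\Gamma$, or the same for $B',\cP'$.}
Distinct polynomials of degree at most $d^2$ agree at $(\tau,\sigma)$ with probability at most $d^2/(Q-K)\le2d^2/Q$. So this event has probability at most $4\Lambda'd^2/Q$.

\item[(c)] \emph{$(y',B,B')=(y,P\circ\Gamma,S\circ\Gamma)$ for some $P\in\cP$ and $S\in\cP'$.}
This triple equals $\Psi_\Gamma(z)$ for some $z$. Since $\Gamma$ passes through $p_1,\dots,p_K$, the polynomials $P,S$ agree with $P_z,S_z$ at these points, and $y=\varphi(z)$. Hence $(y,P,S)$ satisfies \eqref{eq:sum} at $x$. But $y\ne\varphi(z^P)$, so by \eqref{eq:sz} this event has probability at most $2\Lambda'^2d/Q$.
\end{enumerate}

Altogether, the query is consistent with probability at most
\[
\delta+\frac\Lambda Q+\Lambda\Big(2\eta+\frac{4\Lambda'd^2}Q+\frac{2\Lambda'^2d}Q\Big)\le\delta+\frac\delta2+\frac{7\Lambda\Lambda'^2d^2}{Q}\le2\delta .\qedhere
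\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reader}}

The recursion ends with a trivial reader. If $\dim\cZ\le\ell$, use a single main cell holding the coordinates of $z$, and query it together with $v_\varphi$. This is a $(2,\ell,0,1,\delta_0)$-reader for every $\delta_0>0$.

Let $J=\lceil7/\eps\rceil$ and $m=\lceil\theta^{\eps/6}\rceil$. Put $D_0=M^4$, $m_0=\lceil4\theta/t\rceil$, and $m_j=m$ for $1\le j\le J$. For $0\le j\le J$ define
\[
h_j=\lceil D_j^{1/m_j}\rceil,\qquad d_j=3m_jh_j,\qquad D_{j+1}=d_j^5 .
\]
Then $D_j\le h_j^{m_j}$ and $2\le h_j\le2D_j^{1/m_j}$, so
\begin{equation}\label{eq:rec}
\log D_{j+1}\le5\log(6m_j)+\frac5{m_j}\log D_j .
\end{equation}
Since $t\ge2\log\theta$, the case $j=0$ gives $\log D_1=O(\min\{t,\theta\})$. For large $M$ we have $m\ge10$, and then \eqref{eq:rec} gives $\log d_j=O(t)$ for every $j$. Iterating \eqref{eq:rec} from $j=1$ and using $m^J\ge\theta^{7/6}$, we get for large $M$
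\[
\log D_{J+1}\le\frac{5\log(6m)}{1-5/m}+\Big(\frac5m\Big)^J\cdot O(\theta)\le5\log(6m)+1 .
\]
Thus $D_{J+1}\le2(6m)^5\le\theta^\eps$, and spaces of dimension at most $D_{J+1}$ have the trivial reader with $\ell=\lfloor\theta^\eps\rfloor$.

Start from that reader with $\delta_0=2^{-t-J-2}$, and apply Lemma~\ref{lem:compose} with $(m_j,h_j)$ for $j=J,J-1,\dots,0$. The error doubles at each step and ends at $2^{-t-1}$. Every list bound is at most $(32/\delta_0)^{J+1}=2^{O(t)}$. So if $C$ is large enough in terms of $\eps$, then $Q=2^{Ct}$ meets the hypothesis of the lemma at every step, and the final list has size at most $\sqrt Q$. The resulting reader has
\[
q=2+3(J+1)=O(1/\eps),\qquad R\le\sum_{j=0}^J(3m_j+6)=O(\theta/t+\theta^\eps).
\]
Finally, computing a query takes interpolation and linear algebra in spaces of dimension polynomial in $d_j$ and $h_j^{m_j}\le2^{m_j}D_j$. This takes time $\poly(M,Q^R)$.\qed

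\end{document}
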